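# The diameter of LPS Ramanujan graphs and the covering exponent of golden gates: from 2 to 5/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Lubotzky–Phillips–Sarnak graph $X_{p,q}$ has diameter at most $(\frac53+o(1))\log_p|X_{p,q}|$. The previous constant, $2$, is the one that the Ramanujan property gives for every Ramanujan graph. We also lower the upper bound for Sarnak's covering exponent from $2$ to $\frac53$, both for integer points on $S^3$ and for the Clifford+$T$ gates. The underlying result is strong approximation for sums of four squares with exponent $5$ in place of $6$. All results are unconditional.

## 1. Introduction

### Previous results

Let $p\ne q$ be primes congruent to $1$ modulo $4$, and let $X_{p,q}$ be the $(p+1)$-regular Ramanujan graph of Lubotzky, Phillips and Sarnak [LPS] and Margulis [M]. It is a Cayley graph of $\mathrm{PSL}_2(\mathbb F_q)$ if $p$ is a square modulo $q$, and a bipartite Cayley graph of $\mathrm{PGL}_2(\mathbb F_q)$ otherwise. Thus $|X_{p,q}|\asymp q^3$. It was shown in [LPS] that
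$$\operatorname{diam}X_{p,q}\le 2\log_p|X_{p,q}|+O(1).$$
Sardari [S1] proved the lower bound $\frac43\log_p|X_{p,q}|-O(1)$ in the bipartite case, and conjectured that $\frac43$ is always the true constant. Typical distances are $(1+o(1))\log_p|X_{p,q}|$ by [S1, LP].

The Diophantine problem behind this is to solve $x_1^2+\dots+x_4^2=N$ with $x$ in a given class modulo $q$ and $x/\sqrt N$ in a given cap of radius $\delta$. Sardari [S2] solved it for $N\gg(q/\delta)^{6+\varepsilon}$ and conjectured that $6$ can be replaced by $4$.

For caps alone, Sarnak [Sa] showed that the covering exponent lies between $\frac43$ and $2$. The same bounds hold for golden gates such as Clifford+$T$ [Sa, PS]. Browning, Kumaraswamy and Steiner [BKS] obtained $\frac43$ for $S^3$ assuming a twisted Linnik conjecture, and noted that known estimates for sums of Kloosterman sums give nothing below $2$.

To my knowledge, none of these upper exponents has been improved unconditionally.

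### New results

**Theorem 1.** For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $p,q$ as above,
$$4\log_pq-\log_p36\ \le\ \operatorname{diam}X_{p,q}\ \le\ (5+\varepsilon)\log_pq+C_\varepsilon .$$
In particular, $\operatorname{diam}X_{p,q}\le(\frac53+o(1))\log_p|X_{p,q}|$ for fixed $p$ as $q\to\infty$.

The upper bound is the main assertion. The lower bound is a short variant of Sardari's argument. It includes the non-bipartite graphs of prime level, which were left open in [S1].

**Theorem 2.** For every $\varepsilon>0$ there is $C_\varepsilon$ with the following property. Let $q\ge1$ be any integer, let $N$ be coprime to $2q$, and let $g\in\mathbb Z^4$, $\xi\in S^3$ and $0<\delta\le1$. Suppose that $|x|^2=N$, $x\equiv g\pmod q$ is soluble in $\mathbb Z_\ell^4$ for each prime $\ell\mid q$, and that
$$N\ge C_\varepsilon(q/\delta)^{5+\varepsilon}.$$
Then there is $x\in\mathbb Z^4$ with
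$$|x|^2=N,\qquad x\equiv\pm g\pmod q,\qquad |x/\sqrt N-\xi|\le\delta .$$

Taking $q=1$, every cap of radius $N^{-1/5+\varepsilon}$ contains a normalized representation of each large odd $N$. The previous radius was $N^{-1/6+\varepsilon}$. Multiplication by the quaternion $1+\mathbf i$ extends this to $N$ divisible by a bounded power of $2$. Hence the covering exponent of $S^3$ is at most $\frac53$.

**Theorem 3.** Let $\varepsilon>0$ and $0<\delta\le 1$. Every single-qubit unitary is, up to a phase, within $\delta$ in operator norm of an ancilla-free Clifford+$T$ circuit with at most
$$(5+\varepsilon)\log_2(1/\delta)+C_\varepsilon$$
$T$ gates. Thus the covering exponent of Clifford+$T$ is at most $\frac53$.

The previous worst-case coefficient was $6$.

We do not reach the conjectured constant $\frac43$. The constants $C_\varepsilon$ are ineffective, because we use Siegel's lower bound for class numbers.

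### Method

Put $B=q/\delta$. The expected number of solutions in Theorem 2 is about $N/B^3$, and the spectral argument has error $N^{1/2+\varepsilon}$. We save a factor $B^{1/2}$ in three steps.

1. We attach a lattice to each target $(g,\xi)$. The difference of the vector-valued theta functions of two targets is cuspidal. Deligne's theorem bounds the difference of the two solution counts in terms of short lattice vectors (§2).
2. The short vectors contribute little, except possibly those on a single line (§3).
3. Using the three-squares theorem, we construct a second target that has many solutions and whose lattice agrees with the given one on that line (§4). The contribution of the line then cancels exactly.

Combining the Petersson norm of a theta series with Deligne's bound is classical; see [W] and its references. Estimating norms of theta kernels, and of their differences, by counting lattice points is central to work on the sup-norm problem by Steiner [St] and by Khayutin, Nelson and Steiner [KNS]. Our short vectors are essentially the dual frequencies in the circle method of [S2, BKS].

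**Notation.** We write $e(t)=e^{2\pi it}$, $\tau$ for the divisor function, and $|\cdot|$ for the Euclidean norm. In estimates, $\varepsilon>0$ is arbitrarily small and may change from line to line. Implied constants depend at most on $\varepsilon$.

## 2. Comparing two lattices

### 2.1. Theta functions

Put $Q(x)=|x|^2/2$ on $\mathbb R^4$. Let $A$ be a finite abelian group with a quadratic form $Q_A:A\to\mathbb Q/\mathbb Z$, and let $H\ge1$ be an integer with $HQ_A=0$.

An *$A$-lattice* is a lattice $\mathcal L\subset\mathbb R^4$ with a surjective homomorphism $x\mapsto[x]\in A$, called the *label*, such that:

- $Q(x)\equiv Q_A([x])\pmod 1$ for all $x\in\mathcal L$;
- the kernel of the label is the dual lattice of $\mathcal L$.

The kernel is then an even lattice with discriminant form $(A,Q_A)$. An orthogonal image of an $A$-lattice is again an $A$-lattice.

In $G=\mathrm{SL}_2(\mathbb R)$ write
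$$\mathsf n_u=\begin{pmatrix}1&u\\0&1\end{pmatrix},\qquad \mathsf a_y=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\qquad \mathsf k_\alpha=\begin{pmatrix}\cos\alpha&\sin\alpha\\-\sin\alpha&\cos\alpha\end{pmatrix}.$$
The Weil representation $\omega$ of $G$ acts continuously on the Schwartz space $\mathcal S(\mathbb R^4)$ and preserves the $L^2$-norm. It satisfies
$$\omega(\mathsf n_u)\phi(x)=e(uQ(x))\phi(x),\qquad \omega(\mathsf a_y)\phi(x)=y\,\phi(\sqrt y\,x),$$
and the Weyl element acts as minus the Fourier transform. Define
$$\Theta_{\mathcal L,\phi}(h)=\sum_{x\in\mathcal L}(\omega(h)\phi)(x)\,\mathbf e_{[x]}\in\mathbb C^A .$$

We use the following standard facts (see [Shn, §1] and [Bo, §4]). For $\gamma\in\mathrm{SL}_2(\mathbb Z)$,
$$\Theta_{\mathcal L,\phi}(\gamma h)=\rho(\gamma)\Theta_{\mathcal L,\phi}(h),$$
where the unitary representation $\rho$ depends only on $(A,Q_A)$ and is trivial on $\Gamma(H)$. If $\phi=Pe^{-\pi|x|^2}$ with $P$ harmonic and homogeneous of degree $l$, then the components of $\Theta_{\mathcal L,\phi}$ are lifts to $G$ of holomorphic modular forms of weight $l+2$.

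Given two $A$-lattices $\mathcal L,\mathcal L'$, put $\phi_\alpha=\omega(\mathsf k_\alpha)\phi$ and
$$D_n(y,\alpha)=\sum_{\substack{x\in\mathcal L\\Q(x)=n/H}}\phi_\alpha(\sqrt y\,x)\mathbf e_{[x]}-\sum_{\substack{x\in\mathcal L'\\Q(x)=n/H}}\phi_\alpha(\sqrt y\,x)\mathbf e_{[x]} .$$

**Lemma 4.** For every $\phi\in\mathcal S(\mathbb R^4)$ and every $N\ge1$ coprime to $H$,
$$\int_0^{2\pi}\!\!\int_{1/N}^\infty|D_N(y,\alpha)|^2\,dy\,d\alpha\ \le\ \tau(N)^2\int_0^{2\pi}\!\!\int_{\sqrt3/2}^\infty\sum_{n\ge1}|D_n(y,\alpha)|^2\,dy\,d\alpha .\tag{1}$$

*Proof.* Let $F=\Theta_{\mathcal L,\phi}-\Theta_{\mathcal L',\phi}$. The terms $x=0$ cancel, so
$$F(\mathsf n_u\mathsf a_y\mathsf k_\alpha)=y\sum_{n\ge1}D_n(y,\alpha)\,e(nu/H).\tag{2}$$
For a vector-valued function $f$ such that $|f|$ is left $\mathrm{SL}_2(\mathbb Z)$-invariant, put
$$\|f\|_2^2=\int_0^{2\pi}\!\!\int_{\mathcal F}|f(\mathsf n_u\mathsf a_y\mathsf k_\alpha)|^2\,\frac{du\,dy}{y^2}\,d\alpha ,$$
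where $\mathcal F$ is the standard fundamental domain. Up to a factor independent of $f$, this is the squared norm in $L^2(\Gamma(H)\backslash G;\mathbb C^A)$.

Since $|f|$ has period $1$ in $u$, its mean square over a unit interval equals its mean square over $[0,H]$. So Parseval's identity applies. As $y\ge\sqrt3/2$ on $\mathcal F$, the double integral on the right of (1) is at least $\|F\|_2^2$.

Let $\Delta$ be the set of integral matrices of determinant $N$ congruent to $\operatorname{diag}(1,N)$ modulo $H$, and put
$$T_Nf(h)=N^{-1/2}\sum_{m\in\Gamma(H)\backslash\Delta}f(N^{-1/2}mh).$$
This operator on $L^2(\Gamma(H)\backslash G)$ is bounded and commutes with right translations. It is normal, because its adjoint is its product with a commuting diamond operator. On holomorphic cusp forms of weight $k\ge2$ it is $N^{-(k-1)/2}$ times the classical Hecke operator. By Deligne's theorem [D], its eigenvalues there have modulus at most $\tau(N)$.

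Let $V$ be the spectral subspace of $T_N$ for the closed disc of radius $\tau(N)$. It is closed and $G$-invariant, and it contains all these cusp forms. We claim that the components of $F$ lie in $V$.

For $\phi=Pe^{-\pi|x|^2}$ with $P$ harmonic and homogeneous, the components are cusp forms by (2) and the transformation law. The map $\phi\mapsto F$ is $G$-equivariant. It is continuous from $\mathcal S(\mathbb R^4)$ to $L^\infty$, as one sees by estimating (2) on $\mathcal F$. Differentiating the action of $\mathsf n_u$ therefore gives the claim for $\phi=Q^jPe^{-\pi|x|^2}$. These functions span a dense subspace of $\mathcal S(\mathbb R^4)$, which proves the claim. Hence
$$\|T_NF\|_2\le\tau(N)\|F\|_2,$$
once we know that $|T_NF|$ is $\mathrm{SL}_2(\mathbb Z)$-invariant.

To check this, let $\gamma\in\mathrm{SL}_2(\mathbb Z)$. Choose $\gamma'\in\mathrm{SL}_2(\mathbb Z)$ congruent to $\operatorname{diag}(1,N)\,\gamma\operatorname{diag}(1,N)^{-1}$ modulo $H$. Then $\Delta\gamma=\gamma'\Delta$, so $T_NF(\gamma h)=\rho(\gamma')T_NF(h)$, as required.

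Finally, $\Gamma(H)\backslash\Delta$ has representatives
$$\gamma_a\begin{pmatrix}a&bH\\0&d\end{pmatrix},\qquad ad=N,\quad a>0,\quad 0\le b<d,$$
where $\gamma_a\in\mathrm{SL}_2(\mathbb Z)$ is congruent to $\operatorname{diag}(a^{-1},a)$ modulo $H$ [Shm, Prop. 3.36]. Summing over $b$ in (2) gives
$$T_NF(\mathsf n_u\mathsf a_y\mathsf k_\alpha)=N^{-1/2}y\sum_{ad=N}a\,\rho(\gamma_a)\sum_{n\ge1}D_{dn}(ay/d,\alpha)\,e(anu/H).$$
The coefficient of $e(u/H)$ is $N^{-1/2}yD_N(y/N,\alpha)$. Since $\mathcal F$ contains the region $|u|\le\frac12$, $y\ge1$, Parseval's identity shows that $\|T_NF\|_2^2$ is at least the left side of (1). ∎

### 2.2. Points in caps

Fix $\xi\in S^3$ and $K\ge2$. Write $x=x_\parallel\xi+x_\perp$ with $x_\perp\perp\xi$, and put
$$\|x\|^2=\|x\|_\xi^2=|x_\perp|^2+K^{-2}x_\parallel^2 .$$
Fix also $\mu\in A$ and $N$. For $\delta>0$ and a subspace $E\subset\mathbb R^4$, define
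$$R(\mathcal L,\delta)=\#\{x\in\mathcal L:\ [x]=\mu,\ Q(x)=N/H,\ |x_\perp|\le\delta|x|\},$$
$$S(\mathcal L,E)=\sum_{x\in\mathcal L\setminus E}\|x\|^{-2}e^{-\|x\|^2}.$$
We say that $\mathcal L$ and $\mathcal L'$ *agree on $E$* if $\mathcal L\cap E=\mathcal L'\cap E$ and the labels coincide there.

**Proposition 5.** Let $N$ be large and coprime to $H$. Suppose that the $A$-lattices $\mathcal L,\mathcal L'$ agree on $E$, and that each has at most $N^{3/2}$ vectors with $Q(x)=N/H$. Put $S=S(\mathcal L,E)+S(\mathcal L',E)$. Then
$$R\Big(\mathcal L',\frac1K\Big)\ll R\Big(\mathcal L,\frac{\sqrt{\log N}}K\Big)+1+\tau(N)\Big(\frac{NS\log N\log K}{HK^2}\Big)^{1/2}.$$

*Proof.* Apply Lemma 4 to $\phi(x)=e^{-\pi\|x\|^2}$.

For $z,w$ in the upper half-plane, $\omega(h)$ sends $\exp(\pi iz|x_\perp|^2+\pi iwx_\parallel^2)$ to a multiple of the Gaussian with parameters $hz,hw$. This is checked on generators of $G$. Therefore
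$$\phi_\alpha(x)=c_\alpha\exp(-\pi|x_\perp|^2+\pi iw_\alpha x_\parallel^2),\qquad w_\alpha=\mathsf k_\alpha(iK^{-2}).$$
Direct calculation gives the first two formulas below, and unitarity gives the third:
$$\operatorname{Im}w_\alpha=\frac{K^{-2}}{\cos^2\alpha+K^{-4}\sin^2\alpha},\qquad|\operatorname{Re}w_\alpha|\le|\tan\alpha|,\qquad|c_\alpha|^2=(\cos^2\alpha+K^{-4}\sin^2\alpha)^{-1/2}.$$
In particular,
$$|\phi_\alpha|\le|c_\alpha|\,\phi,\qquad\int_0^{2\pi}|c_\alpha|^2\,d\alpha\ll\log K.\tag{3}$$

*The right side of (1).* Distinct vectors with the same label differ by a vector of an even lattice, so they are at least $\sqrt2$ apart. On a sphere $|x|=r$, the points with $|x_\perp|\le t$ lie within $\sqrt2\,t$ of $\pm r\xi$. So at most $O((1+t)^4)$ lattice vectors with a given label lie there.

Consequently, for $y\ge\sqrt3/2$, the sum of $e^{-\pi y\|x\|^2}$ over the vectors with a given label and a given value of $Q$ is $O(1)$. The square of any subsum is then at most a constant times that subsum. The vectors in $E$ cancel in $D_n$, so (3) gives
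$$\sum_n|D_n(y,\alpha)|^2\ll|c_\alpha|^2\Big(\sum_{x\in\mathcal L\setminus E}e^{-\pi y\|x\|^2}+\sum_{x\in\mathcal L'\setminus E}e^{-\pi y\|x\|^2}\Big).\tag{4}$$
After integration, the right side of (1) is $\ll\tau(N)^2S\log K$.

*The left side of (1).* Restrict to the region
$$|\alpha|\le\frac1{20\log N},\qquad t:=\frac{2yN}H\in[K^2,2K^2].$$
It lies in $y\ge1/N$ and has measure $\asymp HK^2/(N\log N)$. On it we have $\operatorname{Im}w_\alpha\le2K^{-2}\le\frac12$ and $|\operatorname{Re}w_\alpha|\le2|\alpha|$.

If $Q(x)=N/H$ and $s=|x_\perp|/|x|$, then
$$\phi_\alpha(\sqrt y\,x)=\big(c_\alpha e^{\pi iw_\alpha t}\big)\cdot\exp\big(-\pi ts^2(1+iw_\alpha)\big).$$
The first factor is independent of $x$ and has modulus $\asymp1$. The second factor has modulus at most $1$, and:

- if $s>\sqrt{\log N}/K$, its modulus is at most $N^{-\pi/2}$, so these terms total $O(1)$;
- if $s\le\sqrt{\log N}/K$, its argument has absolute value at most $\pi/5$, so its real part is positive;
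- if $s\le1/K$, its real part is at least $\frac12e^{-2\pi}$.

Take the $\mu$-component of $D_N$, divide by the first factor, and take real parts. Throughout the region we get
$$R(\mathcal L',1/K)\ll R(\mathcal L,\sqrt{\log N}/K)+1+|D_N(y,\alpha)| .\tag{5}$$
Now choose a point of the region at which $|D_N|^2$ is at most its mean, and apply (1). ∎

## 3. The lattice of a target

In §§3–4 we assume that
$$q\text{ is even},\quad\gcd(N,q)=1,\quad K\ge2,\quad B:=qK\le N^{1/5},\quad N\text{ is large}.\tag{6}$$
Identify $\mathbb Z^4$ with the quaternion order $\mathcal O=\mathbb Z[\mathbf i,\mathbf j,\mathbf k]$, and let $\mathcal O_0\cong\mathbb Z^3$ be its pure part. Note that $\langle g,x\rangle=\operatorname{Re}(\bar gx)$.

A *target* is a pair $(g,\xi)\in\mathcal O\times S^3$ with $|g|^2\equiv N\pmod{8q^2}$. In particular, $g$ is invertible modulo every power of $q$. Put
$$r(g,\xi;\delta)=\#\{x\in\mathcal O:\ |x|^2=N,\ x\equiv g\ (\mathrm{mod}\ 2q),\ \sin\angle(x,\xi)\le\delta\}.$$
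Define
$$\Lambda_g=\mathbb Zg+q\mathcal O=\{x\in\mathcal O:\bar gx\in\mathbb Z+q\mathcal O_0\},\qquad\mathcal L_g=\frac1{\sqrt2\,q}\Lambda_g .$$
Let $H=4q^2$, choose $N^*$ with $NN^*\equiv1\pmod H$, and put
$$A=\mathbb Z/2q^2\mathbb Z\times\mathcal O_0/2\mathcal O_0,\qquad Q_A(a,w)=N^*(a^2+q^2|w|^2)/H .$$
These data do not depend on $g$. If $x\in\Lambda_g$ and $\bar gx=a+qw$ with $a\in\mathbb Z$ and $w\in\mathcal O_0$, give $x$ and its image in $\mathcal L_g$ the label $(a,w)$.

This makes $\mathcal L_g$ an $A$-lattice. The label is surjective because $\bar g$ is invertible modulo $2q^2$. It is compatible with $Q_A$ because $|g|^2|x|^2=a^2+q^2|w|^2$. By polarization, its kernel lies in the dual of $\mathcal L_g$. Finally, $\mathcal L_g$ has covolume $1/(4q)$ and $|A|=16q^2$. So the kernel has covolume $4q$ and equals the dual.

Take $\mu=(N,0)$. A vector $x\in\mathcal O$ with $|x|^2=N$ lies in $\Lambda_g$ and has label $\mu$ if and only if $x\equiv g\pmod{2q}$. Indeed, label $\mu$ gives $\bar gx\equiv\bar gg\pmod{2q}$. Conversely, if $x=g+2qu$, comparing norms gives $q\mid\langle g,u\rangle$. Then $\bar gx=|g|^2+2q\bar gu$ yields the label $\mu$. Thus
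$$R(\mathcal L_g,\delta)=r(g,\xi;\delta).\tag{7}$$

Let $\lambda_1\le\dots\le\lambda_4$ be the successive minima of $\mathcal L_g$ for $\|\cdot\|_\xi$.

**Lemma 6.** Any linearly independent $x_1,\dots,x_j\in\mathcal L_g$ satisfy
$$\|x_1\|\cdots\|x_j\|\ge\frac1{4B}.\tag{8}$$
Moreover, $S(\mathcal L_g,E)\ll B\log B$ in each of the following cases:

(a) $E=0$ and $\lambda_1\ge\frac1{12}B^{-1/2}$;

(b) $E$ is the line spanned by a nonzero $u\in\mathcal L_g$ with $\|u\|\le B^{-1/2}$.

*Proof.* The exterior product of $j$ vectors of $\mathbb Zg+q\mathcal O$ is divisible by $q^{j-1}$. Hence $x_1,\dots,x_j$ span a Euclidean volume of at least $q^{j-1}(\sqrt2q)^{-j}\ge1/(4q)$. Contracting one direction by a factor $K$ divides this volume by at most $K$. This proves (8).

By the standard count in terms of successive minima, and by (8),
$$\#\{x\in\mathcal L_g:\|x\|\le t\}\ll\prod_{j=1}^4(1+t/\lambda_j)\ll1+t/\lambda_1+B(t^2+t^4).$$
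Suppose that some $x\in\mathcal L_g\setminus E$ has $\|x\|\le t$.

In case (a), $t\ge\lambda_1\gg B^{-1/2}$, and so $1+t/\lambda_1\ll(t/\lambda_1)^2\ll Bt^2$.

In case (b), applying (8) to $u,x$ gives $t\gg B^{-1/2}$. Hence $\lambda_2\ll t$, and so $1+t/\lambda_1\ll t^2/(\lambda_1\lambda_2)\ll Bt^2$.

In both cases, the number of vectors outside $E$ with $\|x\|\le t$ is $O(B(t^2+t^4))$, and it is zero unless $t\gg B^{-1/2}$. Summing over dyadic $t$ finishes the proof. ∎

## 4. A target with many solutions and a prescribed line

We use two classical facts.

**Three squares** (Gauss and Siegel [Si]). If $m>0$ and $m\not\equiv0,4,7\pmod8$, then $m$ has $\gg m^{1/2-\varepsilon}$ primitive representations as a sum of three squares.

**Factorization.** If $z\in\mathcal O$ is primitive and $|z|^2=NM$ with $N$ odd, then $z=\bar xv$ for some $x,v\in\mathcal O$ with $|x|^2=N$ and $|v|^2=M$.

For the second fact, let $\mathcal H$ be the Hurwitz order. The right ideal $z\mathcal H+N\mathcal H$ has reduced norm $N$, because at each odd prime $\ell$ the element $z$ has Smith form $\operatorname{diag}(1,\ell^e)$. This ideal is principal and has a generator $\bar x\in\mathcal O$. Then $v=\bar x^{-1}z\in\mathcal H$ and $Nv=xz\in\mathcal O$. Since $[\mathcal H:\mathcal O]=2$, we get $v\in\mathcal O$.

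**Proposition 7.** Assume (6). Let $(g,\xi)$ be a target, and let $v\in\mathcal O$ be primitive with $M=|v|^2\le N$. Then there are a target $(g',\xi')$ and $\sigma\in O(4)$ such that $\sigma\xi'=\xi$, the $A$-lattices $\sigma\mathcal L_{g'}$ and $\mathcal L_g$ agree on $\mathbb Rv$, and
$$r(g',\xi';1/K)\gg N^{1-\varepsilon}B^{-3}.$$

*Proof.* **Step 1: the data on the line.** Let $b$ be the largest divisor of $q$ that divides the pure part of $\bar gv$. Write
$$q=bd,\qquad\bar gv=a_0+bw_0\qquad(a_0\in\mathbb Z,\ w_0\in\mathcal O_0).$$
No prime divisor of $d$ divides $w_0$. Hence $\Lambda_g\cap\mathbb Rv=\mathbb Z\,dv$, and $dv$ has label $(da_0,w_0)$.

The element $\bar gv$ is nonzero modulo every prime divisor of $q$, including $2$. In particular, $\gcd(a_0,b)=1$.

Replacing $v$ by $-v$ at the outset if necessary, we may assume that $\beta=\angle(v,\xi)\le\pi/2$. Put $\eta=1/(4K)$ and $\theta=\beta+\eta$.

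**Step 2: many pairs with the same data.** For $a=a_0+2qbs$ with $s\in\mathbb Z$, put $m(a)=(NM-a^2)/b^2$. Since $|g|^2\equiv N\pmod{8q^2}$, this is an integer, and
$$m(a_0)\equiv|w_0|^2\pmod{8d^2},\qquad m(a)=m(a_0)-4a_0ds-4q^2s^2.\tag{9}$$
Restrict $s$ to one class modulo $4$, as follows.

- If $w_0\not\equiv0\pmod2$, take $s\equiv0\pmod4$ and $\nu=1$. Then $m(a)\equiv|w_0|^2\not\equiv0,4,7\pmod8$.
- If $w_0\equiv0\pmod2$, then $a_0$ and $d$ are odd. Since $q$ is even, (9) lets us choose the class so that $m(a)/4\equiv1\pmod4$. Take $\nu=2$.

We further require that
$$\arccos\big(a/\sqrt{NM}\big)\in[\beta+\eta,\ \beta+2\eta].\tag{10}$$
This confines $a$ to an interval of length $\asymp\sqrt{NM}\,\theta/K$. By (6), that length is $\gg\sqrt N/K^2\ge N^{1/10}q^2$, which is much larger than the modulus $8qb$. So there are $\gg\sqrt{NM}\,\theta/(Kqb)$ admissible values of $a$. Each has $m(a)\asymp NM\theta^2/b^2$.

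For each such $a$, there are $\gg m(a)^{1/2-\varepsilon}$ vectors $w\in\nu\mathcal O_0$ with
$$|w|^2=m(a),\qquad w/\nu\text{ primitive},\qquad w\equiv w_0\pmod2 .$$
The last condition is automatic if $\nu=2$. If $\nu=1$, it costs at most a factor $3$: the number of odd coordinates is determined by $m(a)$ modulo $4$, and we may permute coordinates cyclically. In both cases, no prime divisor of $d$ divides $w$.

The quaternion $z=a+bw$ has norm $NM$, and it is primitive. Indeed, $z\equiv\bar gv\not\equiv0\pmod2$, while an odd prime dividing $z$ would divide both $b$ and $a_0$. Factor it as $z=\bar xv'$, with $|x|^2=N$ and $|v'|^2=M$. Then $v'$ is primitive and $\langle x,v'\rangle=a$. As in Step 1,
$$\Lambda_x\cap\mathbb Rv'=\mathbb Z\,dv',\qquad[dv']=(da,w)=(da_0,w_0)\ \text{ in }A.\tag{11}$$

We have produced $\gg N^{1-\varepsilon}M\theta^2/(Kqb^2)$ distinct pairs $(x,v')$. By Jacobi's four-square formula, there are $O(M^{1+\varepsilon})$ possible $v'$. Fix one for which the corresponding set $\mathcal X$ of vectors $x$ satisfies
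$$|\mathcal X|\gg N^{1-\varepsilon}\theta^2/(Kqb^2).\tag{12}$$

**Step 3: $\mathcal X$ meets $O(q^\varepsilon d^2)$ classes modulo $2q$.** Let $\ell\mid q$ be prime, with $\ell^e\,\|\,q$ and $\ell^f\,\|\,d$. It suffices to show that $\mathcal X$ meets $O(\ell^{2f})$ classes modulo $\ell^e$, with an absolute implied constant.

Suppose first that $\ell\nmid M$ or $\ell=2$. Since $a\equiv a_0\pmod q$, the class of $z$ modulo $\ell^e$ is determined by $w$ modulo $\ell^f$. If $f>0$, then $\ell\nmid w$, and $|w|^2\equiv|w_0|^2\pmod{\ell^f}$ by (9). Solving for a unit coordinate of $w$ shows that there are $O(\ell^{2f})$ possibilities.

The identity $M\bar x=z\overline{v'}$ then determines $x$ modulo $\ell^e$ up to $O(1)$ choices. For $\ell=2$ we use here that $8\nmid M$, which holds because $v$ is primitive.

Suppose now that $\ell$ is odd and divides $M$. Then $\ell\nmid b$, since otherwise $a_0^2\equiv|g|^2M\equiv0\pmod\ell$. So $f=e$. Every $x\in\mathcal X$ satisfies
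$$|x|^2\equiv N,\qquad\langle x,v'\rangle\equiv a_0\pmod{\ell^e}.$$
Modulo $\ell$ this system has at most $2\ell^2$ solutions, because a nondegenerate quaternary form does not vanish identically on a hyperplane. Moreover, $x$ and $v'$ are independent modulo $\ell$, because the pure part $bw$ of $\bar xv'$ is nonzero modulo $\ell$. So the relevant solutions are nonsingular, and Hensel's lemma gives at most $2\ell^{2e}$ classes.

**Step 4: pigeonhole.** By (10), the direction of each $x\in\mathcal X$ is within angle $2\eta$ of the set
$$\Sigma=\{\xi'\in S^3:\angle(v',\xi')=\beta\}.$$
This is a possibly degenerate $2$-sphere of radius $\sin\beta$. It has an $\eta$-net of size $O(\theta^2K^2)$. By (12) and Step 3, there are a net point $\xi'$ and a class modulo $2q$ such that
$$\gg\frac{N^{1-\varepsilon}\theta^2}{Kqb^2}\cdot\frac1{d^2\,\theta^2K^2}=\frac{N^{1-\varepsilon}}{B^3}$$
elements of $\mathcal X$ lie in that class and within angle $3\eta<1/K$ of $\xi'$. Let $g'$ be one of them.

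The pairs $(v',\xi')$ and $(v,\xi)$ have the same Gram matrix, so some $\sigma\in O(4)$ maps the first to the second. By (11), $\sigma\mathcal L_{g'}$ and $\mathcal L_g$ agree on $\mathbb Rv$. ∎

## 5. Proof of Theorem 2

Assume (6), and let $(g,\xi)$ be a target. We first construct an $A$-lattice $\mathcal L'$ that agrees with $\mathcal L_g$ on a subspace $E$ and satisfies
$$R(\mathcal L',1/K)\gg N^{1-\varepsilon}B^{-3},\qquad S(\mathcal L_g,E)+S(\mathcal L',E)\ll B\log B.\tag{13}$$

*Case 1: $\lambda_1\le B^{-1/2}$.* Let $E$ be the line through a shortest vector of $\mathcal L_g$. A primitive $v\in\mathcal O\cap E$ has $|v|\le\sqrt2\,qK\lambda_1$, so $|v|^2\le2B\le N$. Take $\mathcal L'=\sigma\mathcal L_{g'}$ from Proposition 7. Lemma 6(b) applies to both lattices, and (13) follows.

*Case 2: $\lambda_1>B^{-1/2}$.* Take $E=0$. We need a target with many solutions and no very short vector. We obtain it from an auxiliary target.

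Choose $M\equiv N\pmod{8q}$ with $8B\le M\le16B$. Since $M$ is odd, Jacobi's formula shows that there is a primitive $v\in\mathcal O$ of norm $M$. Since $N/M\equiv1\pmod{8q}$, there is an integer $t$ with $t^2M\equiv N\pmod{8q^2}$.

Then $(tv,v/|v|)$ is a target. Its lattice contains the primitive vector $v/(\sqrt2q)$, whose length in the associated norm is
$$\sqrt{M/2}\,/B\in[2B^{-1/2},\sqrt8\,B^{-1/2}].$$
Apply Proposition 7 to this target and to $v$. We obtain a target $(g',\xi')$ with $\gg N^{1-\varepsilon}B^{-3}$ solutions, whose lattice has a primitive vector of that same length.

Every nonzero vector of $\mathcal L_{g'}$ is either an integer multiple of that vector or independent of it. By (8), the first minimum of $\mathcal L_{g'}$ is therefore at least $\frac1{12}B^{-1/2}$. Let $\mathcal L'$ be the image of $\mathcal L_{g'}$ under any rotation taking $\xi'$ to $\xi$. Lemma 6(a) applies to both lattices, and (13) follows.

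Now insert (13) and (7) into Proposition 5. Its counting hypothesis holds by Jacobi's formula, and $HK^2=4B^2$. We find that every target satisfies
$$N^{1-\varepsilon}B^{-3}\ \ll\ r\big(g,\xi;\sqrt{\log N}/K\big)+N^{1/2+\varepsilon}B^{-1/2}.\tag{14}$$

Consider the data of Theorem 2, and write $5+\varepsilon_0$ for the exponent there. Replace $q$ by $2q$. Using local solubility, change $g$ within its class modulo the original modulus so that $(g,\xi)$ is a target. If the original modulus was odd, solubility at $2$ follows from Lagrange's theorem.

Take $K=2\sqrt{\log N}/\delta$. If $C_{\varepsilon_0}$ is large, then $N$ is large and $B\le N^{1/(5+\varepsilon_0/2)}$, so (6) holds. For $\varepsilon$ small in terms of $\varepsilon_0$, the last term of (14) is smaller than the left side by a power of $N$.

Hence there is $x\equiv g$ with $|x|^2=N$ and $\sin\angle(x,\xi)\le\delta/2$. One of $\pm x$ has the required properties. ∎

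## 6. Proof of Theorem 1

We recall the description of $X_{p,q}$ from [LPS, §3]. There is an isomorphism $\mathcal O/q\mathcal O\cong M_2(\mathbb F_q)$ taking the norm to the determinant. The vertices are the invertible classes modulo scalars, restricted to those of square norm when $p$ is a square modulo $q$. The generators are the quaternions of norm $p$ congruent to $1$ modulo $2$, up to sign. Every $x\equiv1\pmod2$ of norm $p^k$ is $\pm p^j$ times a product of $k-2j$ generators, for some $j\ge0$.

**Upper bound.** Let $g$ represent a vertex. Among any two consecutive integers $k$, there is one for which $p^k/|g|^2$ is a square modulo $q$. For this $k$, rescale and lift $g$ so that
$$|g|^2\equiv p^k\pmod q,\qquad g\equiv1\pmod2 .$$
Put $N=p^k$. The local conditions of Theorem 2 hold for the modulus $2q$. At $q$ this is Hensel's lemma. At $2$, use $(\sqrt N,0,0,0)$ or $(\sqrt{N-4},2,0,0)$ according as $N\equiv1$ or $5\pmod8$.

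By Theorem 2 with $\delta=1$, the vertex is within distance $k$ of the identity as soon as $p^k\ge C_\varepsilon(2q)^{5+\varepsilon}$. The graph is vertex-transitive, so this proves the upper bound.

**Lower bound.** Suppose that the diameter $D$ satisfies $p^D<q^4/36$. The quaternions $\mathbf j$ and $v=1+2\mathbf i+2\mathbf j$ have norms $1$ and $9$, so both define vertices. Hence there are $x,y\equiv1\pmod2$, of norms $p^k,p^l$ with $k,l\le D$, such that
$$\bar{\mathbf j}x=a+qw,\qquad\bar vy=a'+qw'\qquad(w,w'\in\mathcal O_0).$$
Here $a$ is even and $a'$ is odd. Also
$$a^2\equiv p^k,\quad a'^2\equiv9p^l\pmod{q^2},\qquad|a|\le p^{k/2},\quad|a'|\le3p^{l/2}.$$

Since $3p^{D/2}<q^2/2$, two integers that are prime to $q$, have absolute value at most $3p^{D/2}$, and have congruent squares modulo $q^2$ are equal up to sign. We apply this three times.

- If $k$ is even, then $a=\pm p^{k/2}$, which is odd.
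- If $l$ is even, then $a'=\pm3p^{l/2}$. So $w'=0$ and $y=\pm p^{l/2}v/3\notin\mathcal O$.
- If $k$ and $l$ are odd, put $m=\max(k,l)$. Then $3ap^{(m-k)/2}=\pm a'p^{(m-l)/2}$, but the two sides have different parity.

Each case is a contradiction. ∎

## 7. Proof of Theorem 3

We carry out the same three steps over $\mathfrak o=\mathbb Z[\sqrt2]$. No labels are needed, because the lattice is unimodular.

Subscripts $1,2$ denote the two real embeddings. For totally positive $N,M\in\mathfrak o$, write $\mathbf N=N_1N_2$ and $\mathbf M=M_1M_2$. The ring $\mathfrak o$ is Euclidean and has narrow class number one. Its different has the totally positive generator $\mathfrak d=4+2\sqrt2$. Let
$$\mathcal M=\mathfrak o+\mathfrak o\frac{1+\mathbf i}{\sqrt2}+\mathfrak o\frac{1+\mathbf j}{\sqrt2}+\mathfrak o\frac{1+\mathbf i+\mathbf j+\mathbf k}2 .$$
We use the following known facts.

**(i)** $\mathcal M$ is a maximal order of class number one in a quaternion algebra unramified at all finite places [PS, V]. Consequently it is self-dual for the reduced trace, and it has $O(\mathbf M^{1+\varepsilon})$ elements of reduced norm $M$. Every primitive element of norm $NM$ factors as $\bar xv$ with norms $N$ and $M$. Here *primitive* means not divisible by any prime of $\mathfrak o$.

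**(ii)** If $x\in\mathcal M$ has reduced norm $(2+\sqrt2)^t$, then $x_1/|x_1|\in S^3=\mathrm{SU}(2)$ is, up to a phase, a Clifford+$T$ operator of $T$-count at most $t$ ([Sa], [PS, §4.1.3]).

**(iii)** Consider an $\mathfrak o$-order in a CM quadratic extension of $\mathbb Q(\sqrt2)$, with discriminant of norm $\mathbf D$. By Eichler's theorem [V, Ch. 30], its number of optimal embeddings in $\mathcal M$, up to conjugation by $\mathcal M^\times$, is its class number. This is $\gg\mathbf D^{1/2-\varepsilon}$, by the Brauer–Siegel theorem and the class number formula for orders. (The regulators and unit indices involved are bounded.)

**(iv)** Holomorphic Hilbert cusp forms whose weights are even and at least $2$ satisfy the Ramanujan conjecture [Bl].

By (ii), Theorem 3 is the case $N=(2+\sqrt2)^t$, $\mathbf N=2^t$, of the following statement.

**Proposition 8.** Let $N\in\mathfrak o$ be totally positive, let $\xi\in S^3$ and $0<\delta\le1$, and suppose that $\mathbf N\ge C_\varepsilon\delta^{-5-\varepsilon}$. Then some $x\in\mathcal M$ of reduced norm $N$ satisfies $\big|x_1/|x_1|-\xi\big|\le\delta$.

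*Proof.* Put $K=2\sqrt{\log\mathbf N}/\delta$. We may assume that $\mathbf N$ is large and that $K^5\le\mathbf N^{1-\varepsilon_1}$, for some $\varepsilon_1>0$ depending only on the exponent in the hypothesis.

Identify $\mathcal M$ with a lattice $\mathcal L\subset\mathbb R^4\times\mathbb R^4$ by
$$x\mapsto\big(\sqrt{2/\mathfrak d_1}\,x_1,\ \sqrt{2/\mathfrak d_2}\,x_2\big).$$
By (i), $\mathcal L$ is even and unimodular. On $\mathbb R^4\times\mathbb R^4$ put $\|(u,u')\|^2=\|u\|_\xi^2+|u'|^2$.

We compare $\mathcal L$ with $\mathcal L'=\sigma\mathcal L$, where $\sigma\in O(4)\times O(4)$. For either lattice, let $R(\cdot,s)$ count the vectors of reduced norm $N$ whose first component makes an angle of sine at most $s$ with $\xi$. Let $E$ be either $0$ or $\mathfrak ov$, where $v$ is a primitive vector of both lattices.

**Step 1: comparison.** The group $\mathrm{SL}_2(\mathbb R)^2$ acts on $\mathcal S(\mathbb R^8)$ by $\omega\otimes\omega$. Let $F$ be the difference of the theta functions of $\mathcal L$ and $\mathcal L'$ formed with $e^{-\pi\|x\|^2}$. It is invariant under $\Gamma=\mathrm{SL}_2(\mathfrak o)$ by Poisson summation, since translations and the Weyl element generate $\Gamma$.

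The second rotation group acts on $F$ by a character, so we suppress it. With $u,y\in\mathbb R^2$ and $D_n$ defined as in §2, now summing over vectors of reduced norm $n$,
$$F(\mathsf n_u\mathsf a_y\mathsf k_\alpha)=y_1y_2\sum_{n\ne0}D_n(y,\alpha)\,e\big(\operatorname{Tr}(nu/\mathfrak d)\big).$$

The group $\Gamma$ has one cusp, so a Siegel set $y_1\asymp y_2\gg1$ covers the quotient. Our test function is even in the first variable. The density argument of Lemma 4 therefore places $F$ in the closed invariant subspace generated by holomorphic cusp forms of weights $(l+2,2)$ with $l$ even.

Define $T_N$ as before, using all matrices over $\mathfrak o$ of determinant $N$ and the normalizing factor $\mathbf N^{-1/2}$. It is self-adjoint, and (iv) gives $\|T_NF\|_2\ll\mathbf N^\varepsilon\|F\|_2$. Using upper triangular representatives, the Fourier coefficient of index $1$ of $T_NF$ is
$$\mathbf N^{-1/2}y_1y_2D_N(y/N,\alpha).$$

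Let $Y$ be the box
$$K^2\le2y_1N_1/\mathfrak d_1\le2K^2,\qquad1\le2y_2N_2/\mathfrak d_2\le2,$$
which has area $\asymp K^2/\mathbf N$. The region $u\in\mathbb R^2/\mathfrak o$, $y/N\in Y$ has $y_1y_2\asymp K^2$. A diagonal element of $\Gamma$ moves it into a fixed Siegel set, so it maps to the quotient with bounded multiplicity. Parseval's identity now gives
$$\int_0^{2\pi}\!\!\int_Y|D_N|^2\,dy\,d\alpha\ll\mathbf N^\varepsilon\int_0^{2\pi}\!\!\int_{y_1\asymp y_2\gg1}\sum_n|D_n|^2\,dy\,d\alpha .\tag{15}$$

The vectors of a given reduced norm with $\|x\|\le t$ lie in two Euclidean balls of radius $2t$. So the proof of (4) applies, with weight $e^{-c'y_1\|x\|^2}$ for an absolute $c'>0$. Integrating over the two variables $y_1\asymp y_2$, the right side of (15) is $\ll\mathbf N^\varepsilon S$. Here, for an absolute $c>0$,
$$S=\sum_{x\in\mathcal L\setminus E}\|x\|^{-4}e^{-c\|x\|^2}+\sum_{x\in\mathcal L'\setminus E}\|x\|^{-4}e^{-c\|x\|^2}.$$

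For $y\in Y$, the Gaussian in the second variable is $\asymp1$ and is the same for all vectors of reduced norm $N$. Hence (5) holds, with $\mathbf N$ in place of $N$ in the logarithms, for $|\alpha|\le1/(20\log\mathbf N)$. We conclude that
$$R(\mathcal L',1/K)\ll R(\mathcal L,\delta/2)+1+\mathbf N^{1/2+\varepsilon}K^{-1}S^{1/2}.\tag{16}$$

**Step 2: short vectors.** Consider either lattice, with successive minima $\lambda_1\le\dots\le\lambda_8$ over $\mathbb Z$. The lattice is integral, so the product of the lengths $\|\cdot\|$ of any $\mathbb Z$-independent vectors is at least $1/K$. Applying this to $x,\sqrt2x,x',\sqrt2x'$ gives
$$\|x\|\,\|x'\|\gg K^{-1/2}\qquad\text{for $\mathfrak o$-independent }x,x'.\tag{17}$$

Suppose that either (a) $E=0$ and $\lambda_1\gg K^{-1/4}$, or (b) $E$ contains a nonzero vector of length at most $K^{-1/4}$. If a vector outside $E$ has length at most $t$, then $t\gg K^{-1/4}$. In case (b) this follows from (17), and we also get $\lambda_4\ll t$.

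In both cases, $t^j/(\lambda_1\cdots\lambda_j)\ll Kt^4$ for $0\le j\le4$. For $j\ge4$ this ratio is at most $Kt^j$. So there are $O(K(t^4+t^8))$ vectors outside $E$ of length at most $t$. If (a) or (b) holds for both lattices, dyadic summation gives
$$S\ll K\log K.\tag{18}$$

**Step 3: a lattice with many solutions.** Let $v\in\mathcal M$ be primitive, of reduced norm $M$ with $\mathbf M\le\mathbf N$. We claim that, for any $\xi$, some $\mathcal L'=\sigma\mathcal L$ contains $v$ as a primitive vector and satisfies
$$R(\mathcal L',1/K)\gg\mathbf N^{1-\varepsilon}K^{-3}.\tag{19}$$

We may assume that $\beta=\angle(v_1,\xi)\le\pi/2$. Put $\eta=1/(4K)$ and $\theta=\beta+\eta$. Consider the $a\in\mathfrak o$ with
$$\arccos\frac{a_1}{2\sqrt{N_1M_1}}\in[\beta+\eta,\beta+2\eta],\qquad|a_2|\le\sqrt{N_2M_2}.$$
These conditions define a rectangle of area $\asymp\sqrt{\mathbf{NM}}\,\theta/K\gg\mathbf N^{1/10}$. Multiplication by a unit makes its sides comparable. So the number of such $a$ is comparable to this area.

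For each $a$, the ring $\mathfrak o[Z]/(Z^2-aZ+NM)$ is a CM order with $\mathbf D\asymp\mathbf{NM}\theta^2$. By (iii), its optimal embeddings give $\gg\mathbf D^{1/2-\varepsilon}$ elements $z\in\mathcal M$ of trace $a$ and norm $NM$. They are primitive, by optimality.

Factoring $z=\bar xv'$ gives $\gg\mathbf N^{1-\varepsilon}\mathbf M\theta^2/K$ pairs $(x,v')$ in total. In each pair, $v'$ is primitive and $\angle(x_1,v_1')\in[\beta+\eta,\beta+2\eta]$.

Apply the pigeonhole principle to the $O(\mathbf M^{1+\varepsilon})$ choices of $v'$. Then apply it to an $\eta$-net, of size $O(\theta^2K^2)$, in $\{\xi':\angle(v_1',\xi')=\beta\}$. This yields $v'$ and $\xi'$ with $\gg\mathbf N^{1-\varepsilon}K^{-3}$ solutions within angle $3\eta$ of $\xi'$. Choose $\sigma=(\sigma_1,\sigma_2)$ with $\sigma v'=v$ and $\sigma_1\xi'=\xi$. This proves the claim.

**Step 4: conclusion.** Suppose first that $\mathcal L$ has $\lambda_1\le K^{-1/4}$. A shortest vector $x$ has $|x_1|\ll K^{3/4}$ and $|x_2|\ll K^{-1/4}$. It is therefore an $\mathfrak o$-multiple of a primitive $v$ with $\mathbf M\ll K$. Apply Step 3 to $v$ and take $E=\mathfrak ov$. Then (b) holds for both lattices.

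Otherwise take $E=0$. Let $m=\lceil K^{1/4}\rceil$, choose a unit $u\in\mathfrak o$ with $|u_1|\asymp K^{1/2}$, and put $v=u(1+2m\mathbf i)$. This element is primitive, because $1+2m\mathbf i$ has trace $2$ and odd norm. It has $\mathbf M\asymp K$.

Apply Step 3 to $v$, with $\xi_0=v_1/|v_1|$ in place of $\xi$. Since $|v_1|/K\asymp|v_2|\asymp K^{-1/4}$, the norm attached to $\xi_0$ satisfies
$$\|tv\|\asymp K^{-1/4}(|t_1|+|t_2|)\gg K^{-1/4}\qquad(0\ne t\in\mathfrak o).$$
By (17), the resulting lattice has first minimum $\gg K^{-1/4}$. Rotate its first component so that $\xi_0$ goes to $\xi$, and call the result $\mathcal L'$. Then (a) holds for both lattices.

In either case, (16), (18) and (19) give
$$\mathbf N^{1-\varepsilon}K^{-3}\ll R(\mathcal L,\delta/2)+\mathbf N^{1/2+\varepsilon}K^{-1/2}.$$
Since $K^5\le\mathbf N^{1-\varepsilon_1}$, taking $\varepsilon$ small shows that $R(\mathcal L,\delta/2)>0$. If $x$ is counted here, one of $\pm x$ is the required element. ∎
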